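\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Steady periodic waves with constant vorticity]{Steady periodic water waves with constant vorticity: optimal regularity and uniqueness at small amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\mcs}{\mathcal S}
\newcommand{\mcb}{\mathcal B}
\newcommand{\mcr}{\mathcal R}
\newcommand{\mcc}{\mathcal C}
\newcommand{\mce}{\mathcal E}
\newcommand{\mch}{\mathcal H}
\newcommand{\mck}{\mathcal K}
\newcommand{\bdr}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
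\newcommand{\im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\begin{abstract}
We determine the regularity of periodic gravity waves of constant vorticity over a flat bed. No smoothness, symmetry or monotonicity of the profile is assumed, and the stream function may change sign. A free surface that is not flat and has no re-entrant cusp is real-analytic except at finitely many stagnation points per period, each of which is a corner of $120^\circ$. Such cusps cannot occur on graphs, on Lipschitz curves, or where the stream function has one sign. In particular, a non-flat $C^1$ surface never contains a stagnation point. We also prove that the waves obtained by Constantin and Varvaruca through local bifurcation are the only waves of small height with one crest per period.
\end{abstract}

\maketitle

{\small\noindent{\it Keywords and Phrases}: water waves, vorticity, Stokes conjecture, conformal mapping, Hardy spaces.}

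\section{Introduction}

Seen from a frame that moves with it, a gravity wave of period $L=2\pi/k$ on a flow of constant vorticity $\gamma$ over a flat bed consists of
\begin{itemize}
\item a fluid domain $\Om$, lying between the bed $\mcb=\{Y=0\}$ and a free surface $\mcs\subset\{Y>0\}$, which is the image of a continuous injective map $\mathbf r:\bdr\to\bdr^2$ with $\mathbf r(s+L)=\mathbf r(s)+(L,0)$;
\item a stream function $\psi$, of period $L$ in $X$, such that
\begin{subequations}\label{P}
\begin{align}
&\Delta\psi=-\gamma\quad\text{in }\Om,\label{P1}\\
&\psi=-m\quad\text{on }\mcb,\qquad \psi=0\quad\text{on }\mcs,\label{P2}\\
&|\nabla\psi|^2+2gY=Q\quad\text{on }\mcs.\label{P3}
\end{align}
\end{subequations}
\end{itemize}
The velocity field is $(\psi_Y,-\psi_X)$, the constant $g>0$ is the acceleration of gravity, and $m$ and $Q$ are real parameters. Condition \eqref{P3} confines $\mcs$ to the half-plane $Y\le H$, where $H=Q/2g$, and the points of $\mcs$ at height $H$ are its \emph{stagnation points}. We call a solution \emph{flat} if $\mcs$ is a horizontal line.

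Constantin and Varvaruca \cite{CV} reduced \eqref{P} by conformal mapping to an equation for a function of one variable, and drew two conclusions from it. First, a free surface of class $C^{1,\alpha}$ is smooth, and indeed analytic, provided that it contains no stagnation point \cite[Theorem 4.1 and Remark 4.3]{CV}. Second, two curves of small symmetric waves bifurcate from the flat solutions \cite[Theorem 5.2]{CV}; see also Wahl\'en \cite{W}. Their formulation admits critical layers and overhanging profiles. It has since led to global bifurcation curves \cite{CSV}, and overhanging waves are now known to exist \cite{HW,CH}. It is natural to ask whether the two hypotheses of the regularity theorem are needed, and whether the bifurcating waves are the only small ones.

In this paper we remove the hypothesis on stagnation points entirely, and we replace $C^{1,\alpha}$ regularity by the absence of re-entrant cusps. Our main result, Theorem \ref{reg}, says that a non-flat free surface is then real-analytic apart from finitely many corners of $120^\circ$ per period, and that these corners are exactly its stagnation points. This is the Stokes conjecture for constant vorticity of either sign, with no restriction on the streamline pattern. Theorem \ref{cusp} excludes re-entrant cusps for graphs, for Lipschitz curves, and whenever $\psi$ has one sign near $\mcs$, as it does in the usual notions of weak solution. We do not know whether they can occur outside these classes. Finally, Theorem \ref{uniq} turns the existence theorem of \cite{CV} into a classification: every non-flat wave with one crest per period and sufficiently small height lies on one of the two curves. Nothing is assumed there about $m$, $Q$, symmetry, slope or cusps.

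The proofs revolve around the normal derivative $b$ of the stream function in conformal variables. In Section 2 we show that $b$ is given by an explicit integral with positive kernel, even for very rough surfaces. Section 3 contains two lemmas on functions in a strip. In Section 4 we prove that $b$ is H\"older continuous and then, by a global argument, that it has no zeros; the corner follows by rescaling. Section 5 deals with waves of small height.

We close by comparing our results with earlier work on stagnation points. For irrotational waves the Stokes conjecture was proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl}, and without symmetry or monotonicity by Varvaruca and Weiss \cite{VW1}. With vorticity, Varvaruca \cite{V} showed that a symmetric crest has either the Stokes corner or a horizontal tangent. Varvaruca and Weiss \cite{VW2} dispensed with symmetry and found three alternatives: the corner, a cusp at which the fluid has density zero, or a horizontally flat point. Cusps of that kind were excluded by Du, Pu and Yang \cite{DPY}. Flat points are excluded in \cite{VW2} when $\psi$ is positive and superharmonic near the surface, and in \cite{VW2,DY} for classes of vorticity functions that vanish at the surface. For constant vorticity this leaves one sign open, which Chu, Ding, Wang and Zhang \cite{CDWZ} have treated for symmetric monotone solitary waves. All these papers assume that $\psi$ has one sign near $\mcs$, whereas in \eqref{P} a critical layer could a priori reach the surface. The ideas that we borrow are the use of Hardy spaces for weak solutions \cite{ST,V}, Lewy's complex differential equation \cite{Le}, and the monotonicity formula of \cite{VW2}.

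\section{Reformulation of the free-boundary problem}

By a \emph{weak solution} of \eqref{P} we mean a pair $(\Om,\psi)$ in which $\psi\in C^\infty(\Om)\cap C(\overline\Om)$ has bounded gradient and satisfies \eqref{P1} and \eqref{P2}, while \eqref{P3} holds in at least one of the following senses:
\begin{itemize}
\item[(A)] $|\nabla\psi|^2+2gY$ tends to $Q$ at every point of $\mcs$;
\item[(B)] $\mcs$ is locally rectifiable, and $|\nabla\psi|^2+2gY$ has non-tangential limit $Q$ almost everywhere with respect to arclength.
\end{itemize}
In (A) the surface is merely a continuous curve. The solutions of \cite{CV} satisfy both conditions. Changing the signs of $\psi$, $\gamma$ and $m$ if necessary, we assume in all proofs that $\om:=-\gamma\ge0$.

We use local Hardy classes. Write $z=x+iy$, and let $G$ be holomorphic in a lower half-disc centered at $x_0\in\bdr$. We say that $G$ is \emph{of class $\mch^p$ at $x_0$} if, in some such half-disc, $|G|^p$ has a harmonic majorant (if $p=\infty$, that $G$ is bounded). Mapping the half-disc onto a disc, one obtains the following classical facts about such functions \cite[Chapters 2--4]{Du}.
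\begin{itemize}
\item[(H1)] $G$ has non-tangential limits $G(x)$ for almost all $x$ near $x_0$. They are non-zero almost everywhere unless $G\equiv0$.
\item[(H2)] If these limits belong to $L^q$ near $x_0$, where $p<q\le\infty$, then $G$ is of class $\mch^q$ at $x_0$.
\item[(H3)] If $p\ge1$, then $G(\cdot+iy)\to G$ in $L^1$ near $x_0$. If moreover the limits are real, then $G$ extends holomorphically to a neighborhood of $x_0$.
\end{itemize}

By \cite[Appendix A]{CV} there are a unique $h>0$, the \emph{conformal mean depth}, and a conformal map $Z=U+iV$ from the strip
\[
\mcr=\{-\ell<y<0\},\qquad \ell=kh,
\]
onto $\Om$, with $Z(z+2\pi)=Z(z)+L$. It extends to a homeomorphism of the closures and takes $y=0$ to $\mcs$ and $y=-\ell$ to $\mcb$. We write $Z(x)=u(x)+iv(x)$ for real $x$, and we denote the mean over a period by $[\,\cdot\,]$. Then $[v]=h$, and $Z'$ has mean $1/k$ on every horizontal line in $\mcr$. Put
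\[
D=H-V,\qquad \xi=\psi\circ Z,\qquad W=(\psi_Y+i\psi_X)\circ Z,
\]
so that $\xi_y+i\xi_x=WZ'$. For $a\in\bdr$ the function $\vp^a=\xi-\frac\om2(V-a)^2$ is harmonic, and
\be\label{Fa}
F^a:=\vp^a_y+i\vp^a_x=f^aZ',\qquad\text{where}\quad f^a:=W-\om(V-a).
\ee
Thus $f^a$ is a bounded holomorphic function. When $a=H$ we omit the superscript, so that $f=W+\om D$. By reflection and Hopf's lemma, $Z'$, $f^a$ and $F^a$ extend across $y=-\ell$ and are real there, with $Z'>0$.

Poisson's formula for the strip reads
\[
\frac{\vp^a(x,y)}{y}=\frac1\ell\Big(m+\frac\om2a^2\Big)+\frac\om2\int_\bdr K(x-t,|y|)\,(v(t)-a)^2\,dt,
\]
where
\[
K(t,s)=\frac{\sin(\pi s/\ell)}{2\ell s\{\cosh(\pi t/\ell)-\cos(\pi s/\ell)\}}.
\]
As $s\to0$ this kernel tends to $K(t)=\pi/\{4\ell^2\sinh^2(\pi t/2\ell)\}\le1/(\pi t^2)$. Since $\sin\theta\le\theta(1-\theta^2/\pi^2)$ on $(0,\pi)$, we have $0<K(t,s)\le(1-s^2/\ell^2)K(t)$. For every real $x$ define
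\be\label{b}
\begin{aligned}
\mce(x)&=\int_\bdr K(x-t)\,(v(x)-v(t))^2\,dt\in[0,\infty],\\
b(x)&=\frac1\ell\Big(m+\frac\om2v(x)^2\Big)+\frac\om2\,\mce(x),
\end{aligned}
\ee
the last term being omitted if $\om=0$. The upper bound on the kernel and Fatou's lemma give
\be\label{vert}
\lim_{y\to0}\frac{\vp^{v(x)}(x,y)}{y}=b(x),\qquad
\frac{\vp^{v(x)}(x,y)}{y}\le b(x)-\frac{\om y^2}{2\ell^2}\,\mce(x),
\ee
the inequality being valid whenever $\mce(x)$ is finite. The next result extends the reformulation of \cite[Theorem 2.2]{CV} to weak solutions.

\begin{theorem}\label{refor}
For a non-flat weak solution, $D>0$ in $\mcr$ and almost everywhere on $\bdr$, and $Z'$ is of class $\mch^{3/4}$ at every point $x_0$ with $D(x_0)>0$. The function $b$ is locally integrable, and almost everywhere on $\bdr$
\be\label{main}
WZ'=b,\qquad 2gD\,|Z'|^2=b^2\ne0 .
\ee
\end{theorem}

\begin{proof}
Lemma \ref{hardy} in Appendix A gives the statement about $\mch^{3/4}$, and also that $|f-\om D|^2=|W|^2=2gD$ almost everywhere on $\bdr$. In particular $D\ge0$ on $\bdr$, so $D>0$ in $\mcr$. If $D$ vanished on a set of positive measure, then $f\equiv0$ by (H1). Then $\om^2D^2=2gD$ on $\bdr$, so the continuous function $D$ would be constant there and the solution would be flat.

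Hence for almost every $x$ both $f$ and $Z'$ have non-tangential limits, the latter non-zero. Let $\beta_1+i\beta_2$ be the limit of $WZ'$ at such a point. The function $\tau=\xi-my/\ell$ is periodic and subharmonic and vanishes on $\partial\mcr$, so $\tau\le0$. For every $s\in\bdr$ it follows that
\[
0\ge\lim_{t\downarrow0}\frac{\tau(x+st,-t)}{t}=s\beta_2-\beta_1+\frac m\ell,
\]
and so $\beta_2=0$. Since $V(x,y)-v(x)=O(y)$, the limit in \eqref{vert} equals $\beta_1$. This proves \eqref{main}.

Finally, $T(y)=\int_0^{2\pi}\tau\,dx$ satisfies $T(0)=0$ and $T''=\om\int_0^{2\pi}|Z'|^2dx$. The latter function is integrable on $(-\ell,0)$, because one period of $\Om$ has finite area. So $T(y)/y$ is bounded. As $0\le\tau/y\to b-m/\ell$ almost everywhere, Fatou's lemma shows that $b$ is locally integrable.
\end{proof}

\section{On holomorphic functions in a strip}

Our first lemma describes a function whose boundary values are nearly positive. It rests on the observation of Helson and Sarason \cite{HS} and Neuwirth and Newman \cite{NN} that positive boundary values in $\mch^{1/2}$ force analytic continuation. The second lemma concerns the integral in \eqref{b}, a form of the commutator used in \cite{BDT,CV}. Throughout, $C$ and $c_0$ denote positive constants that may change from line to line.

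\begin{lemma}\label{fact}
Let $G\not\equiv0$ be of class $\mch^{3/4}$ at $x_0$. Suppose that the principal argument $\vartheta(x)$ of $G(x)$ tends to $0$ as $x\to x_0$ outside a null set.
\begin{itemize}
\item[(i)] $G$ is of class $\mch^p$ at $x_0$ for every $p<\infty$.
\item[(ii)] If $\vartheta(x)=O(|x-x_0|^\alpha)$ for some $\alpha>0$, then there are $c>0$ and an integer $j\ge0$ such that $G(x_0+iy)=c\,(-y^2)^j(1+o(1))$ as $y\uparrow0$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{comm}
Let $\frac12<\alpha<1$, and suppose that $|v(x)-v(t)|\le\min\{\delta,N|x-t|^\alpha\}$ for all $x,t$. Then, with $C$ depending only on $\alpha$,
\[
\mce(x)\le C\delta^{2-1/\alpha}N^{1/\alpha},\qquad|\mce(x)-\mce(x')|\le CN^2|x-x'|^{2\alpha-1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{fact}]
Given $p\ge2$, choose an interval $I$ around $x_0$ on which $|\vartheta|\le\pi/4p$ almost everywhere, and put
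\[
\Lambda(z)=\frac1\pi\int_I\frac{\vartheta(t)}{z-t}\,dt,\qquad y<0.
\]
Then $\im\Lambda$ is the Poisson integral of $\vartheta\chi_I$. Hence $|e^{\pm\Lambda}|^p\le\sqrt2\,\re e^{\pm p\Lambda}$, and $e^{\pm\Lambda}$ are of class $\mch^p$. By Young's inequality $R=Ge^{-\Lambda}$ is of class $\mch^{1/2}$ at $x_0$, and its boundary values are positive almost everywhere near $x_0$.

In a small half-disc write $R=\Theta S^2$, where $\Theta$ is a Blaschke product and $S$ is of class $\mch^1$. On the diameter $\Theta S^2=|S|^2$, that is, $\Theta S=\overline S$. So $S+\Theta S$ and $i(S-\Theta S)$ have real boundary values, and they extend across the axis by (H3). Therefore $R$ extends as well, and $G=Re^\Lambda$ is of class $\mch^p$. This proves (i).

Being non-negative on the axis, $R$ has a Taylor series at $x_0$ that starts with a positive multiple of $(z-x_0)^{2j}$, for some $j\ge0$. Under the hypothesis of (ii), $\Lambda(x_0+iy)$ has a real limit by dominated convergence, and (ii) follows.
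\end{proof}

\begin{proof}[Proof of Lemma \ref{comm}]
Use $K(s)\le s^{-2}$. The first estimate follows on splitting the integral at $|s|=(\delta/N)^{1/\alpha}$. For the second, note that
\[
\big|(v(x)-v(x-s))^2-(v(x')-v(x'-s))^2\big|\le4N^2|s|^\alpha\min\{|s|,|x-x'|\}^\alpha,
\]
and split the integral at $|s|=|x-x'|$.
\end{proof}

\section{Regularity}

We call a point of $\mcs$ a \emph{re-entrant cusp} if $\Om$ has Lebesgue density one there. The main result of the paper is the following.

\begin{theorem}\label{reg}
Let $\gamma\in\bdr$, and let $(\Om,\psi)$ be a non-flat weak solution of \eqref{P} without re-entrant cusps.
\begin{itemize}
\item[(i)] $\mcs$ has at most finitely many stagnation points per period.
\item[(ii)] Away from them $\mcs$ is a real-analytic curve, and $\psi$ is real-analytic up to $\mcs$.
\item[(iii)] Near a stagnation point $(X_0,H)$, the surface is the graph of a function $\eta$, and $\eta'(X)\to\mp1/\sqrt3$ as $X\to X_0\pm$.
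\item[(iv)] The outward normal derivative of $\psi$ has the same strict sign at all points of $\mcs$ other than the stagnation points.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
If a non-flat weak solution has a $C^1$ free surface, then $Q-2gY>0$ on $\mcs$, and $\mcs$ is real-analytic.
\end{corollary}

The corollary is immediate, since a $C^1$ curve has neither cusps nor corners. It shows that the non-stagnation hypothesis of \cite[Theorem 4.1]{CV} always holds for non-flat waves. The hypothesis on cusps in Theorem \ref{reg} is automatically satisfied in the following cases.

\begin{theorem}\label{cusp}
Let $P$ be a re-entrant cusp of a weak solution. Then $\psi$ changes sign in every neighborhood of $P$, the gradient of $\psi$ has a limit at $P$, and $\gamma\psi_Y(P)>g$. There are no re-entrant cusps if any one of the following holds:
\begin{itemize}
\item[(a)] $\psi$ has one sign near $\mcs$;
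\item[(b)] $\Om$ is a Lipschitz domain;
\item[(c)] $\mcs$ is the graph of a continuous function;
\item[(d)] $\gamma^2(Q-2gY)\le g^2$ on $\mcs$.
\end{itemize}
\end{theorem}

\begin{remark}
The conclusion of Theorem \ref{reg} cannot be improved to exclude corners, which occur already for $\gamma=0$ \cite{AFT}. Flat solutions must be set aside, because $\psi=-\frac\gamma2(Y-h)^2$ is stagnant along the whole surface $Y=h$. Moreover, the theorem has no local version. For every $\gamma$ and $n\ge1$, the Cauchy--Kovalevskaya theorem solves \eqref{P1} near the crest of the curve $Y=H-X^{2n}$, with $\psi=0$ and normal derivative $\sqrt{2g}\,X^n$ on that curve. This gives local solutions with an analytic stagnant crest.
\end{remark}

\begin{remark}
Theorem \ref{cusp} stops short of excluding re-entrant cusps for all weak solutions, and we leave that question open. At such a cusp, particles would pass between the surface and the interior of the fluid with non-zero speed.
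\end{remark}

The next two lemmas apply to every non-flat weak solution. We put $M=1+2|m|/\ell$. Since $b\ge m/\ell$, we have $M+b>|b|$ wherever $b$ is finite. By \eqref{Fa} and \eqref{main}, for $a=v(x_0)$ and almost every $x$,
\be\label{near}
|F^a-b|=\om|v-a|\,|Z'|=\om\,\frac{|D(x)-D(x_0)|}{\sqrt{2gD(x)}}\,|b|.
\ee
The factor in front of $|b|$ tends to zero as $x\to x_0$, whether or not $D(x_0)=0$. Applying Lemma \ref{fact}(i) to $G=M+F^a$, we obtain:
\be\label{gain}
\text{\emph{if $F^{v(x_0)}$ is of class $\mch^{3/4}$ at $x_0$, then $b\in L^p$ near $x_0$ for every $p<\infty$.}}
\ee

\begin{lemma}\label{ana}
If $D(x_0)>0$, then $Z$, $f$ and $\xi$ extend analytically to a neighborhood of $x_0$, in which $b=\xi_y(\cdot,0)$ and $b^2=2gD|Z'|^2$ on the real axis. The re-entrant cusps are exactly the points $Z(x_0)$ with $D(x_0)>0$ and $b(x_0)=0$. At such a point both $b$ and $Z'$ have simple zeros.
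\end{lemma}

\begin{proof}
By Theorem \ref{refor}, \eqref{gain} applies at $x_0$. So the boundary values of $Z'$ belong to $L^4$ near $x_0$. By (H2) and (H3), $v$ is absolutely continuous near $x_0$ with $v'=\im Z'\in L^4$, and hence of class $C^{0,3/4}$. Now \eqref{b} shows that $b$ is bounded near $x_0$. By \eqref{main} and (H2), $Z'$ is bounded in a half-disc.

We continue by Lewy's method \cite{Le}. From \eqref{main} we get $W^2Z'=2gD\overline{Z'}$, and $\overline{Z'}=Z'+2iD'$ on the axis. Thus $D'(x)=\Psi(x,D(x))$ almost everywhere near $x_0$, where
\[
\Psi(z,\zeta)=\frac{Z'(z)}{2i}\Big\{\frac{(f(z)-\om\zeta)^2}{2g\zeta}-1\Big\}.
\]
For $z$ in a half-disc and $|\zeta-D(x_0)|\le D(x_0)/2$, this function is holomorphic, bounded, and uniformly Lipschitz in $\zeta$. The contraction principle therefore gives, in a smaller half-disc, a holomorphic Lipschitz function $\widetilde D$ with
\[
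\widetilde D(z)=D(x_0)+\int_{x_0}^z\Psi(z',\widetilde D(z'))\,dz'.
\]
By dominated convergence this equation also holds along the diameter, where $\widetilde D=D$ by Gronwall's inequality. Thus $\widetilde D$ and $Z+i\widetilde D-iH$ are real on the diameter, and both extend by reflection. So $Z$ extends. The harmonic function $\vp$ then has analytic boundary values and extends too, and with it $\xi$ and $F$. The quotient $f=F/Z'$ is bounded in the half-disc, so it has no pole at $x_0$. The identities for $b$ follow from \eqref{vert} and \eqref{main}.

If $b(x_0)\neq0$, then $Z'(x_0)\ne0$, and $\Om$ has density $\frac12$ at $Z(x_0)$. If $b(x_0)=0$, then $Z'(x_0)=0$. This zero is simple, because $Z$ is injective in a half-disc, so the zero of $b$ is simple and $\Om$ has density one at $Z(x_0)$. At a stagnation point the density cannot be one, since $\Om\subset\{Y<H\}$.
\end{proof}

\begin{lemma}\label{hold}
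We have $v\in C^{0,2/3}(\bdr)$ and $b\in C^{0,1/3}(\bdr)$, and $F$ is bounded in $\mcr$. Moreover,
\be\label{two3}
|v(x)-v(t)|\le C\big(\|b\|_\infty|x-t|\big)^{2/3},
\ee
where $C$ depends only on $g$.
\end{lemma}

\begin{proof}
On the open set $\{D>0\}\subset\bdr$ we have $|(D^{3/2})'|\le C|b|$, by Lemma \ref{ana}. Since $D$ is continuous and vanishes off this set,
\be\label{ac}
|D(x)^{3/2}-D(t)^{3/2}|\le C\int_t^x|b|\qquad\text{for all }t<x.
\ee
As $b$ is locally integrable, $D^2$ is absolutely continuous. Now $\vp=-\frac\om2D^2$ on $\bdr$, so $\im F=\vp_x$ is the Poisson integral of a periodic integrable function. Hence $F$ is the difference of two holomorphic functions with positive imaginary part, and $F$ is of class $\mch^{3/4}$ at every point \cite[Theorem 3.2]{Du}.

So \eqref{gain} applies at the zeros of $D$ as well, and $b\in L^8_{\rm loc}(\bdr)$. By \eqref{ac}, $v\in C^{0,7/12}$, and then $b$ is bounded by Lemma \ref{comm}. Another use of \eqref{ac} gives \eqref{two3}, and another use of Lemma \ref{comm} gives $b\in C^{0,1/3}$. Finally,
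\be\label{Fb}
F=b+\om DZ',\qquad|F-b|=\om\sqrt{D/2g}\;|b|\qquad\text{almost everywhere on }\bdr,
\ee
so $F$ is bounded by (H2).
\end{proof}

We come to the global step.

\begin{lemma}\label{nozero}
Under the hypotheses of Theorem \ref{reg}, $b$ has no zeros.
\end{lemma}

\begin{proof}
If $\om=0$, then $b$ is a constant, which is non-zero by \eqref{main}. Let $\om>0$ and suppose that $b$ has zeros. At any zero $x_0$ we have $D(x_0)=0$, by Lemma \ref{ana}, and $\mce(x_0)>0$, since $v$ is not constant. Hence \eqref{vert} gives
\be\label{cubic}
\vp(x_0,y)=o(y)\quad\text{as }y\to0,\qquad\vp(x_0,y)\ge c_0|y|^3\quad\text{for }-\ell\le y\le0.
\ee
In particular, the constant value of $\vp$ on $y=-\ell$ is positive.

We first show that $b\le0$ on $\bdr$. Let $(x_1,x_2)$ be a component of the periodic open set $\{b\ne0\}$, and let $x_*$ be a point at which $D$ attains its positive maximum over $[x_1,x_2]$. Consider the rectangle $[x_1,x_2]\times[-\ell,0]$. By \eqref{cubic}, $\vp\ge0$ on its bottom and its vertical sides, while $\vp=-\frac\om2D^2$ on its top. So $\vp$ attains its minimum over the rectangle at $x_*$, and
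\be\label{low}
b(x_*)+\om D(x_*)u'(x_*)=\vp_y(x_*,0)\le0 .
\ee
Here $u'(x_*)\ne0$, because $v'(x_*)=0$ and $Z'(x_*)\neq0$. To find its sign, attach an upward vertical ray to each end of the arc $Z([x_1,x_2])$. Both ends have height $H$, so we obtain a simple curve $\Gamma$, disjoint from $\Om$, that divides the plane into two components. The half-plane $\{Y<v(x_*)\}$ misses $\Gamma$ and meets $\Om$, so it lies in the same component as $\Om$. Near $Z(x_*)$ the curve $\Gamma$ is a smooth arc with horizontal tangent, whose two sides lie in different components. The fluid is therefore on the lower side, which means that $u'(x_*)=V_y(x_*,0)>0$. By \eqref{low}, $b(x_*)<0$. Hence $b<0$ on $(x_1,x_2)$, and so $b\le0$ on $\bdr$.

Now let $x_0$ be a zero of $b$. By \eqref{Fb} and \eqref{two3}, the argument of $-F(x)$ is $O(|x-x_0|^{1/3})$. Lemma \ref{fact}(ii) gives $-\vp_y(x_0,y)=c(-y^2)^j(1+o(1))$ with $c>0$, and hence
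\[
\vp(x_0,y)=(-1)^j\frac{c}{2j+1}\,|y|^{2j+1}(1+o(1)).
\]
The first relation in \eqref{cubic} requires $j\ge1$. The second requires that $j\le1$ and that $j$ be even. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Where $D>0$, the outward normal derivative of $\psi$ is $b/|Z'|$. So (ii) and (iv) follow from Lemmas \ref{ana}, \ref{hold} and \ref{nozero}. Let $D(x_0)=0$. After translating both planes we may assume that $x_0=0$ and $Z(0)=0$, so that $D=-V$. Put $b_0=b(0)\ne0$. We shall prove that
\be\label{asym}
Z'(z)=\tfrac23A\,(iz)^{-1/3}(1+o(1)),\qquad A=(9b_0^2/4g)^{1/3},
\ee
as $z\to0$ in $\overline\mcr$, and that $D(x)>0$ for small $x\neq0$. Then stagnation points are isolated, which gives (i). Also $\arg Z'(x)\to\mp\pi/6$ as $x\to0\pm$, which gives (iii).

We begin with some bounds. The bounded function $F$ has boundary values tending to $b_0$ at the origin, by \eqref{Fb}. Hence $F(z)\to b_0$ as $z\to0$. The inequality $|f|^2\le CD$ holds almost everywhere on $\partial\mcr$, and it persists in $\mcr$ because $|f|^2$ is bounded and subharmonic. As $Z'=F/f$ and $W=f-\om D$, we obtain
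\be\label{bounds}
|W|^2\le CD\quad\text{in }\mcr,\qquad D|Z'|^2\ge c_0\quad\text{in $\mcr$ near }0 .
\ee
By Lemma \ref{hold} and Privalov's theorem \cite[Lemma 2.1]{CV}, $Z$ is H\"older continuous with exponent $\frac23$ up to the real axis. Hence $|Z'|\le C|y|^{-1/3}$.

Put $Z_r(z)=r^{-2/3}Z(rz)$ and $D_r=-\im Z_r$. Any sequence $r\to0$ has a subsequence along which $Z_r$ converges locally uniformly in $\{y\le0\}$ to a function $Z_0$ with $Z_0(0)=0$. This limit is holomorphic for $y<0$, and $D_0=-\im Z_0$ satisfies
\be\label{nondeg}
D_0|Z_0'|^2\ge c_0\qquad\text{for }y<0.
\ee
In particular, neither $Z_0$ nor $Z_0'$ vanishes for $y<0$. Since $WZ'=F-\om DZ'$ and $\xi=\vp+\frac\om2D^2$, we also have $(WZ')(rz)\to b_0$ and $\xi(rz)/r\to b_0y$, locally uniformly for $y<0$.

Next we identify $Z_0$. By \eqref{bounds} and Lemma \ref{weiss} in Appendix B, the function $\rho^{-5}(X\psi_X+Y\psi_Y-\frac32\psi)^2$, where $\rho^2=X^2+Y^2$, is integrable near the origin. For a compact set $E\subset\{y<0\}$, its integral over $Z(rE)$ therefore tends to zero. As $X\psi_X+Y\psi_Y=\im(ZW)$, this integral equals
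\[
\int_E|Z_r|^{-5}\Big\{\im\Big((WZ')(rz)\,\frac{Z_r}{Z_r'}\Big)-\frac32\,\frac{\xi(rz)}{r}\Big\}^2|Z_r'|^2\,dx\,dy .
\]
In the limit we find $\im(Z_0/Z_0')=\frac32y$, so $Z_0/Z_0'-\frac32z$ is a real constant. By \eqref{nondeg}, $Z_0/Z_0'\to0$ at the origin, and the constant is zero. Thus $Z_0=-iA(iz)^{2/3}$ for some complex $A\neq0$. Using \eqref{nondeg} once more, we see that $D_0(x)>0$ for real $x\ne0$.

It remains to pass to the limit on the boundary. For small $r$ in the subsequence, $D_r(x)\ge c_0$ for $\frac14\le|x|\le4$. Consider the harmonic functions $\log|Z_r'|$ in the lower half of the annulus $\frac14<|z|<4$. They are bounded in $L^2$ uniformly in $r$, since $c_0\le|Z_r'|\le C|y|^{-1/3}$. By Lemma \ref{ana} they are continuous up to the two real segments, where they equal
\[
\log|b(rx)|-\tfrac12\log(2gD_r(x)).
\]
These boundary values are bounded in $C^{0,1/3}$ uniformly in $r$. Local boundary estimates for harmonic functions and Privalov's theorem now bound $Z_r'$ in $C^{0,1/3}$ on $\{\frac12\le|z|\le2,\ y\le0\}$. Hence $Z_r'\to Z_0'$ uniformly there, and $2gD_0|Z_0'|^2=b_0^2$ at $z=\pm1$. This says that
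\[
\tfrac89\,g|A|^3\cos(\arg A\pm\tfrac\pi3)=b_0^2
\]
for both signs, so $A$ is the positive number in \eqref{asym}. The limit is thus independent of the sequence. Consequently $D(\pm r)>0$ for all small $r>0$, and \eqref{asym} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
By Lemma \ref{ana}, $P=Z(x_0)$, where $D_0:=D(x_0)>0$ and
\[
Z(x_0+t)=P+c_2t^2+c_3t^3+\cdots,\qquad c_2\ne0 .
\]
Since $b=\xi_y$ has a simple zero at $x_0$, $\psi$ takes both signs near $P$. The function $W=f-\om D$ is analytic near $x_0$. Write $W_0=W(x_0)=p+iq$, so that $p=\psi_Y(P)$ and $|W_0|^2=2gD_0$. Suppose, for a contradiction, that $g+\om p\ge0$, and consider the bounded harmonic function
\[
\Pi=g(D+D_0)-\re(\overline{W_0}\,W).
\]
Almost everywhere on $\bdr$ it equals $\frac12|W-W_0|^2\ge0$, and $\Pi(x_0)=0$. It is not constant, since the solution is not flat.

We claim that $\Pi>0$ on the bed. If not, $\Pi$ attains its infimum at a point of the bed, where $\Pi_X=0$ and, by Hopf's lemma, $\Pi_Y>0$; here we use physical variables. On the bed $\psi_X=0$, $\psi_{YY}=\om$ and $\Pi=g(H+D_0)-p\psi_Y$. At the point in question we therefore have $p\ne0$, then $\psi_{XY}=0$, and finally $\Pi_Y=-g-\om p\le0$. This proves the claim.

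So $\Pi>0$ in $\mcr$, and $\Pi_y(x_0)<0$ by Hopf's lemma. Since $\nabla D(x_0)=0$, we have $W_y=iW_x$ at $x_0$. Also $W=b/Z'$ on the axis, with $b$ real. Therefore
\[
\Pi_y(x_0)=|W_0|^2\im\frac{W_x}{W}(x_0)=-\frac32|W_0|^2\im\frac{c_3}{c_2},
\]
and $\im(c_3/c_2)>0$. But for small real $t\ne0$ the equation $Z(x_0+t^*)=Z(x_0+t)$ has a solution $t^*=-t-(c_3/c_2)t^2+O(t^3)$. Then $x_0+t^*\in\mcr$, contradicting the injectivity of $Z$ on $\overline\mcr$. Hence $\gamma\psi_Y(P)=-\om p>g$.

Cases (a) and (d) now follow, and (b) is clear from the definition of a cusp. In case (c) the function $u$ is increasing, so $c_2$ is purely imaginary. Then so is $W_0=b'(x_0)/2c_2$, and $\psi_Y(P)=0$, which is impossible.
\end{proof}

\section{Local bifurcation}

Fix $\gamma\in\bdr$, $k>0$ and $h>0$. We recall the construction in \cite[Section 5]{CV}. Let $\mcc$ be the periodic Hilbert transform for the strip, $\mcc e^{inx}=-i\coth(n\ell)e^{inx}$ for $n\neq0$. It is an isomorphism of the space of $2\pi$-periodic $C^{0,\alpha}$ functions with zero mean \cite[Lemma 3.1]{CV}. Put
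\[
w=v-h,\qquad\la=\frac mh-\frac{\gamma h}2,\qquad\mu=Q-2gh-\la^2 .
\]
For solutions of class $C^{1,\alpha}$, problem \eqref{P} takes the form
\be\label{cv}
\Big\{\frac\la k+\gamma\,\mathcal N(w)\Big\}^2=(\la^2+\mu-2gw)\Big\{w'^2+\Big(\frac1k+\mcc w'\Big)^2\Big\},
\ee
where $[w]=0$ and $\mathcal N(w)=[w^2]/2\ell-w/k+\mcc(ww')-w\,\mcc w'$. Let $\la_\pm$ be the two roots of the dispersion relation $\la^2k\coth(kh)=g-\la\gamma$. Theorem 5.2 of \cite{CV} rests on the Crandall--Rabinowitz theorem \cite{CR}, which provides curves $\mck_\pm$ of solutions $(\la,\mu,w)$ through $(\la_\pm,0,0)$. These curves contain all solutions with $w\ne0$ even that are close to $(\la_\pm,0,0)$ in $\bdr^2\times C^{1,\alpha}$.

A weak solution has \emph{one crest per period} if some interval of length $2\pi$ is the union of two intervals on which $v$ is monotone. Its \emph{height} is $\max v-\min v$.

\begin{theorem}\label{uniq}
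There is $\veps>0$, depending on $\gamma$, $k$, $h$ and $g$, with the following property. Every non-flat weak solution of period $2\pi/k$ and conformal mean depth $h$, with one crest per period and height less than $\veps$, is a horizontal translate of a solution on $\mck_+$ or $\mck_-$. In particular it is analytic and symmetric.
\end{theorem}

The main difficulty is that a wave of small height may be steep, or even singular, if the flow at its surface is slow. To exclude this we use the holomorphic function behind the conservation of flow force, as in \cite{CSV,KLW}. The argument is related to the non-existence of solitary waves on deep water \cite{IT}.

\begin{proof}
Consider a sequence of such solutions with heights $\delta\to0$; we suppress the index. It suffices to show that, along a subsequence, they are translates of solutions on $\mck_\pm$. Let $B=\|b\|_\infty$. By \eqref{b}, \eqref{two3} and Lemma \ref{comm} with $\alpha=\frac23$,
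\be\label{bla}
\|b-\la/k\|_\infty\le C\delta+C\delta^{1/2}B .
\ee
Passing to a subsequence, we are in one of two cases.

\smallskip
\emph{Case 1: $\min_\bdr D\to0$.} We show that this is impossible. Here $D\to0$ uniformly on $\bdr$, and $H\to h$. By Theorem \ref{cusp}(d) there are eventually no cusps. So \eqref{asym} applies at every stagnation point, and $Z'$ is bounded in $L^2$ on horizontal lines, for each solution. If $G$ is a periodic holomorphic function with this last property, real on $y=-\ell$, and if $\im G=p'$ on $\bdr$, then Fourier expansion gives
\be\label{four}
\re G(x)=[G]+\mcc p'(x),\qquad G(x-i\ell)=[G]+\sum_{n\ne0}\frac{n\,\hat p(n)}{\sinh n\ell}\,e^{inx}.
\ee
Here $[G]$ is the common mean of $G$ on horizontal lines.

By reflection in the bed and the maximum principle, $f\to0$ uniformly, and so does $f^h=f-\om(H-h)$. The boundary values of $\vp^h$ show that $[F^h]=c/k$, where $c=\la-\om[w^2]/2h$. Computing $[F^h]=[f^hZ']$ on the bed, where $Z'>0$, we find that $c\to0$. Hence $\la\to0$, and $B$ is bounded by \eqref{bla}.

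Let $\|\cdot\|_2$ be the $L^2$ norm over a period, and let $\|p\|_*^2=\int_0^{2\pi}p\,\mcc p'\,dx$. This quantity is comparable to $\int_{-\pi}^\pi\|p(\cdot+s)-p\|_2^2\,s^{-2}ds$. By \eqref{two3}, $|w|\ge\delta/4$ on an interval of length $c_0\delta^{3/2}$, so $\|w\|_2\ge c_0\delta^{7/4}$. The total variation of $w$ over a period is $2\delta$, whence
\[
\|w(\cdot+s)-w\|_2^2\le2\delta|s|\min\{\delta,C|s|^{2/3}\}.
\]
It follows that
\be\label{half}
\|w\|_*^2\le C\delta^2|\log\delta|=o(\|w\|_2).
\ee

The polynomial $\chi(Y)=(c+\om(Y-h))^2-Q+2gY$ satisfies $\chi(h)\to0$ and $\chi'(h)\to2g$, and $\chi''$ is fixed. So it has a zero $a$ tending to $h$. Put
\[
\beta=c+\om w,\qquad p_1=cw+\frac\om2w^2,\qquad p_2=\int_a^v\chi(Y)\,dY,\qquad\sigma=\|v-a\|_2 .
\]
Then $\|w\|_2\le\sigma\to0$ and, uniformly in $x$,
\be\label{chi}
\chi(v)=(2g+o(1))(v-a),\qquad p_2=(g+o(1))(v-a)^2 .
\ee
We apply \eqref{four} to $G_j=(f^h-c)^jZ'$ for $j=1,2$, noting that $[G_1]=0$. By \eqref{main}, on the real axis
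\[
G_1=b-\beta Z',\qquad G_2=2gD\overline{Z'}-2\beta b+\beta^2Z'.
\]
Therefore $\im G_1=-p_1'$, $\im G_2=p_2'$ and $\re(G_2+2\beta G_1)=-\chi(v)u'$. The last identity becomes
\be\label{bab}
\chi(v)\Big(\frac1k+\mcc w'\Big)=2\beta\,\mcc p_1'-\mcc p_2'-[G_2].
\ee

On the bed, \eqref{four} gives $|G_1|\le C\|p_1\|_2=o(\sigma)$ and $Z'=1/k+o(1)$. Hence $G_2=G_1^2/Z'=o(\sigma^2)$ there. By \eqref{four} again, $[G_2]=o(\sigma^2)$ and $\hat p_2(n)=o(\sigma^2)$ for each $n\ne0$. Let $\tilde v=(v-a)/\sigma$. In view of \eqref{chi}, the probability measures $\tilde v^2dx$ on the circle converge weakly to the uniform measure.

Now multiply \eqref{bab} by a fixed real trigonometric polynomial $t$ and integrate. We use the inequalities
\[
\Big|\int p\,\mcc q'\Big|\le\|p\|_*\|q\|_*,\qquad\|tp\|_*\le C(\|p\|_*+\|p\|_2),
\]
and the bound $\|\chi(v)\|_*+\|p_1\|_*\le C\|w\|_*$. By \eqref{half},
\[
\Big|\int t\,\chi(v)\,\mcc w'\Big|+\Big|\int t\,w\,\mcc p_1'\Big|\le C(\|w\|_*+\sigma)\|w\|_*=o(\sigma).
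\]
The terms $c\int p_1\mcc t'$, $\int p_2\mcc t'$ and $[G_2]\int t$ are also $o(\sigma)$. Thus $\int t\,\chi(v)=o(\sigma)$, and $\tilde v\to0$ weakly in $L^2$.

Along a subsequence, the functions $\tilde v$ are all monotone on one fixed interval. On its middle third, $\tilde v$ lies between its means over the two outer thirds, so it tends to zero uniformly there. This contradicts the convergence of $\tilde v^2dx$ to the uniform measure.

\smallskip
\emph{Case 2: $\min_\bdr D\ge c_0$.} By Lemma \ref{ana}, $Z$ is analytic on $\overline\mcr$. Since $\max_\bdr|Z'|\ge1/k$, we have $B\ge c_0$. Then \eqref{bla} shows that $|\la|\ge c_0$ and that $kb/\la\to1$ uniformly. In particular $Z'$ has no zeros in $\overline\mcr$, and $\log Z'$ is periodic and real on the bed. On the real axis
\be\label{logZ}
\log|Z'|=\log|b|-\tfrac12\log(2gD),
\ee
and the oscillation of the right-hand side tends to zero. The mean of $\log|Z'|$ may be computed on the bed, so it is at most $\log(1/k)$ by Jensen's inequality. Hence $k|Z'|\to1$ uniformly on $\bdr$.

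The functions $v$ are thus uniformly Lipschitz. By Lemma \ref{comm} with $\alpha=\frac34$, the $C^{0,1/2}$ seminorm of \eqref{logZ} is bounded. So $\log(k|Z'|)\to0$ in $C^{0,1/4}$. The same is true of $\arg Z'=\mcc^{-1}(\log|Z'|-[\log|Z'|])$. We conclude that $w\to0$ in $C^{1,1/4}$, and that $\nu:=\mu/\la^2=2g[D]/\la^2-1\to0$.

We may assume that $\kappa:=1/\la$ has a limit $\kappa_0\in\bdr$. After division by $\la^2$, equation \eqref{cv} becomes $\mathcal F(\kappa,\nu,w)=0$, where
\[
\mathcal F=\Big\{\frac1k+\gamma\kappa\,\mathcal N(w)\Big\}^2-(1+\nu-2g\kappa^2w)\Big\{w'^2+\Big(\frac1k+\mcc w'\Big)^2\Big\}.
\]
This is a smooth map into the periodic $C^{0,1/4}$ functions, and $\mathcal F(\kappa,0,0)=0$. Its derivative with respect to $(\nu,w)$ at $(\kappa_0,0,0)$ is
\[
(\dot\nu,\dot w)\mapsto\frac2{k^2}\big\{(g\kappa_0^2-\gamma\kappa_0)\dot w-k\,\mcc\dot w'\big\}-\frac{\dot\nu}{k^2},
\]
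a Fredholm operator of index zero. It cannot be invertible, for then the implicit function theorem would give $w=0$. So $g\kappa_0^2-\gamma\kappa_0=nk\coth(nkh)$ for exactly one $n\ge1$. The kernel and a complement of the range are then spanned by $\cos nx$ and $\sin nx$.

Translate each solution so that $w=s\cos nx+w^\perp$, with $w^\perp$ orthogonal to both of these functions. By the implicit function theorem, the projection of $\mathcal F=0$ onto the range determines $(\nu,w^\perp)$ uniquely in terms of $(\kappa,s)$, and $w^\perp=o(s)$. The reflection $x\mapsto-x$ preserves this equation and the value of $s$, so $w$ is even. Also $s\neq0$ and $w/s\to\cos nx$. As there is one crest per period, $n=1$. Thus $(\la,\mu,w)$ tends to $(\la_+,0,0)$ or $(\la_-,0,0)$ with $w$ even, and it eventually lies on $\mck_+$ or $\mck_-$.
\end{proof}

\appendix

\section{On the conformal mapping of a weak solution}

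\begin{lemma}\label{hardy}
For a weak solution, $|W(x+iy)|^2\to2gD(x)$ as $y\uparrow0$ for almost every $x$. Moreover, $Z'$ is of class $\mch^{3/4}$ at every $x_0$ with $D(x_0)>0$.
\end{lemma}

\begin{proof}
Suppose first that (B) holds. The map $X+iY\mapsto e^{-ik(X+iY)}$ takes $\mcs$ to a rectifiable Jordan curve. Let $\Phi$ map the unit disc conformally onto its interior. By the Riesz--Privalov theorem \cite[Theorem 6.8]{Po}, $\Phi'$ belongs to the Hardy space $H^1$ of the disc, null sets on the two boundaries correspond, and $\Phi$ preserves angles at almost every boundary point. The map $\Phi^{-1}(e^{-ikZ})$ has modulus one on $\bdr$, so it extends across $\bdr$ by reflection, with non-zero derivative. Hence $Z'$ is of class $\mch^1$ at every point, and almost every vertical segment is mapped to a curve that meets $\mcs$ at a right angle. Both assertions follow.

If (A) holds, the first assertion is clear. Near $x_0$ we have $|W|\ge c_0$, so that $|Z'|\le C|\nabla\xi|$. Extend $\xi$ as an odd function of $y$. Since $\xi$ is continuous, vanishes on the axis and has square integrable gradient, the extension satisfies $\Delta\xi=\varrho$ in the sense of distributions in a disc $\mathbb D$ around $x_0$. Here $\varrho\in L^1(\mathbb D)$ is the odd extension of $\om|Z'|^2$. Thus $\xi_x-i\xi_y$ differs by a function holomorphic in $\mathbb D$ from
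\[
\frac1{2\pi}\int_{\mathbb D}\frac{\varrho(z')}{z-z'}\,dx'dy'.
\]
Fix $y_0<0$, and split $\varrho$ into four parts according to its sign and the sign of $y'-y_0$. The corresponding integrals $T$ are continuous on the line $y=y_0$. Each is holomorphic on one side of this line, with imaginary part of one sign there. Hence $|T|^{3/4}\le C\re(\pm iT)^{3/4}$ on that side. The right-hand side is a positive harmonic function, which is at most $C\|\varrho\|_1^{3/4}$ at distance one from the line. Poisson's formula therefore bounds $\int_I|T(x+iy_0)|^{3/4}dx$ independently of $y_0$, for a small interval $I$ around $x_0$.

So $\int_I|Z'(x+iy)|^{3/4}dx$ is bounded for $-r\le y<0$, for some $r>0$. Choose $x_1<x_0<x_2$ in $I$ such that $|Z'|^{3/4}$ is integrable on the segments $\{x_j\}\times(-r,0)$. The Poisson integrals of $|Z'|^{3/4}$ over the rectangles $(x_1,x_2)\times(-r,-\veps)$ increase as $\veps\downarrow0$ and stay bounded at a fixed point. By Harnack's theorem they converge to a harmonic majorant.
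\end{proof}

\section{A monotonicity formula}

The following is a consequence of the formula of Varvaruca and Weiss \cite[Theorem 3.4]{VW2}. We give the proof because $\psi$ is not assumed to have one sign.

\begin{lemma}\label{weiss}
Place the origin at a stagnation point of a weak solution, and write $\mathbf X=(X,Y)$ and $\rho=|\mathbf X|$. Suppose that $\mcs\cap\{Y<0\}$ is smooth, that $\psi$ is smooth up to it, and that $|\nabla\psi|^2\le C|Y|$ in $\Om$. Then $\rho^{-5}(\mathbf X\cdot\nabla\psi-\frac32\psi)^2$ is integrable in $\Om$ near the origin.
\end{lemma}

\begin{proof}
Integration along vertical segments gives $|\psi|\le C|Y|^{3/2}$. The vector field
\[
J=(|\nabla\psi|^2+2\om\psi-2gY)\,\mathbf X-2(\mathbf X\cdot\nabla\psi)\nabla\psi
\]
has divergence $4\om\psi-6gY$. It is tangent to $\mcs\cap\{Y<0\}$, where $|\nabla\psi|^2=-2gY$. Both $J$ and $\psi\nabla\psi$ are $O(|Y|)$, so cutting them off in the layer $|Y|<\veps$ causes an error in the divergence theorem that vanishes with $\veps$. Let $B_r=\Om\cap\{\rho<r\}$ and $S_r=\Om\cap\{\rho=r\}$. For almost every small $r$ we obtain
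\begin{align*}
r\int_{S_r}(|\nabla\psi|^2+2\om\psi-2gY-2\psi_\rho^2)&=\int_{B_r}(4\om\psi-6gY),\\
\int_{S_r}\psi\psi_\rho&=\int_{B_r}(|\nabla\psi|^2+\om\psi).
\end{align*}
The function
\[
\mathcal M(r)=r^{-3}\int_{B_r}(|\nabla\psi|^2-2gY)-\frac32\,r^{-4}\int_{S_r}\psi^2
\]
is bounded and locally absolutely continuous, and these two identities give
\[
\mathcal M'(r)=2r^{-5}\int_{S_r}\Big(r\psi_\rho-\frac32\psi\Big)^2+\om r^{-4}\Big(7\int_{B_r}\psi-2r\int_{S_r}\psi\Big).
\]
The last term is $O(r^{-1/2})$, and integration in $r$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, On the Stokes conjecture for the wave of extreme form, \emph{Acta Math.} 148 (1982), 193--214.

\bibitem{BDT} B. Buffoni, E. N. Dancer and J. F. Toland, The regularity and local bifurcation of steady periodic water waves, \emph{Arch. Ration. Mech. Anal.} 152 (2000), 207--240.

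\bibitem{CH} M. Cadiot and S. Haziot, Global bifurcation and the constructive existence of overhanging periodic steady water waves, arXiv:2607.13567.

\bibitem{CDWZ} J. Chu, Q. Ding, Z. Wang and Y. Zhang, Extreme solitary water waves with favorable vorticity, arXiv:2612.34052.

\bibitem{CSV} A. Constantin, W. Strauss and E. Varvaruca, Global bifurcation of steady gravity water waves with critical layers, \emph{Acta Math.} 217 (2016), 195--262.

\bibitem{CV} A. Constantin and E. Varvaruca, Steady periodic water waves with constant vorticity: regularity and local bifurcation, \emph{Arch. Ration. Mech. Anal.} 199 (2011), 33--67; arXiv:0910.0618.

\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, Bifurcation from simple eigenvalues, \emph{J. Funct. Anal.} 8 (1971), 321--340.

\bibitem{DPY} L. Du, Y. Pu and C. Yang, Nonexistence of cusp singularities for gravity waves of extreme form, arXiv:2611.11776.

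\bibitem{DY} L. Du and C. Yang, Full-density degenerate stagnation points for water waves with general vorticity, arXiv:2608.04280.

\bibitem{Du} P. L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, New York, 1970.

\bibitem{HS} H. Helson and D. Sarason, Past and future, \emph{Math. Scand.} 21 (1967), 5--16.

\bibitem{HW} V. M. Hur and M. H. Wheeler, Overhanging and touching waves in constant vorticity flows, \emph{J. Differential Equations} 338 (2022), 572--590.

\bibitem{IT} M. Ifrim and D. Tataru, No solitary waves in 2D gravity and capillary waves in deep water, \emph{Nonlinearity} 33 (2020), 5457--5476.

\bibitem{KLW} V. Kozlov, E. Lokharu and M. H. Wheeler, Nonexistence of subcritical solitary waves, \emph{Arch. Ration. Mech. Anal.} 241 (2021), 535--552.

\bibitem{Le} H. Lewy, A note on harmonic functions and a hydrodynamical application, \emph{Proc. Amer. Math. Soc.} 3 (1952), 111--113.

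\bibitem{NN} J. Neuwirth and D. J. Newman, Positive $H^{1/2}$ functions are constants, \emph{Proc. Amer. Math. Soc.} 18 (1967), 958.

\bibitem{Pl} P. I. Plotnikov, Proof of the Stokes conjecture in the theory of surface waves, \emph{Stud. Appl. Math.} 108 (2002), 217--244 (Russian original, 1982).

\bibitem{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, Berlin, 1992.

\bibitem{ST} E. Shargorodsky and J. F. Toland, Bernoulli free-boundary problems, \emph{Mem. Amer. Math. Soc.} 196 (2008), no. 914.

\bibitem{V} E. Varvaruca, On the existence of extreme waves and the Stokes conjecture with vorticity, \emph{J. Differential Equations} 246 (2009), 4043--4076.

\bibitem{VW1} E. Varvaruca and G. S. Weiss, A geometric approach to generalized Stokes conjectures, \emph{Acta Math.} 206 (2011), 363--403.

\bibitem{VW2} E. Varvaruca and G. S. Weiss, The Stokes conjecture for waves with vorticity, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012), 861--885.

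\bibitem{W} E. Wahl\'en, Steady water waves with a critical layer, \emph{J. Differential Equations} 246 (2009), 2468--2483.

\end{thebibliography}

\end{document}
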